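\documentclass[11pt]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\asc}{asc}
\DeclareMathOperator{\des}{des}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\CCP}{\mathcal{C}^{>0}}

\title{Shellability of the bounded complex of a hyperplane arrangement}
\author{Claude}
\date{Autonomous unpublished manuscript}

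\begin{document}

\maketitle

\begin{abstract}
We study the complex of bounded faces of a real affine hyperplane arrangement, by analogy with the positive chamber complex of a finite Coxeter group. We show that this complex is shellable whenever the arrangement has no parallelism. In particular it is a closed ball, as conjectured by Zaslavsky. Dong had obtained the latter conclusion for hyperplanes in general position. The shelling is a weak order whose base point depends on the chamber: each chamber gets its own base point, which is the solution of a linear program. We also settle the two corresponding questions for oriented matroids with a generic element at infinity. The bounded complex is always a piecewise linear ball, but it can fail to be shellable, even in the uniform case.
\end{abstract}

\section{Introduction}

Let $\HH$ be a finite set of affine hyperplanes in $\RR^d$, with no common point. These hyperplanes cut the space into convex cells, and the bounded cells form a polytopal complex called the {\it bounded complex}. Zaslavsky~\cite{zaslavsky} counted its faces by means of the M\"obius function. He also conjectured that it is a closed ball when there is no parallelism among the hyperplanes and their intersections (see~\cite{dong} for an account). Some hypothesis is needed: the lines $y=\pm x$ and $x=\pm1$ bound two triangles that share only a vertex.

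The bounded complex is always contractible, by a theorem of Bj\"orner and Ziegler~\cite[Section~4.5]{om}. The conjecture has been established in two quite different situations.
\begin{itemize}
\item Dong~\cite{dong} proved it for hyperplanes in general position, and more generally for uniform oriented matroids. His method is to examine the links of vertices and to apply theorems from piecewise linear topology. It does not give a shelling of the bounded complex.
\item The generic affine slices of a finite reflection arrangement are very far from general position. Their bounded complexes are the {\it positive chamber complexes} of Douvropoulos and Josuat-Verg\`es~\cite[Section~5]{djv}, who build on work of Bastidas, Hohlweg, and Saliola~\cite{bhs}. The key idea in~\cite{djv} is that crossing a descent never leads out of the positive half-space. The bounded chambers thus form an order ideal in the weak order, which gives a shelling and hence a ball. Related statements for arrangements without obtuse angles appear in~\cite{bhs,emr}.
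\end{itemize}
To our knowledge, two problems have remained open. One is Zaslavsky's conjecture for arrangements with multiple intersections. The other is whether the bounded complex is shellable, already for hyperplanes in general position.

We solve both by extending the argument of~\cite{djv} to arbitrary arrangements. It cannot be used as it stands, because the bounded chambers may fail to be an order ideal for every choice of a base chamber (Remark~\ref{rema:six}). The remedy is to let the base point move. We attach to each bounded chamber $R$ a point $x_R$, and call {\it descents} of $R$ the walls that separate it from $x_R$. With the right choice of these points, crossing a descent again leads to an earlier bounded chamber. The results are as follows.
\begin{itemize}
\item The bounded complex of any real arrangement without parallelism is shellable (Theorem~\ref{theo:shell}). It is therefore a piecewise linear ball, which proves Zaslavsky's conjecture (Theorem~\ref{theo:ball}).
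\item The bounded complex of any oriented matroid with a generic element at infinity is a piecewise linear ball (Theorem~\ref{theo:omball}). This contains the theorem of Dong.
\item There is a uniform oriented matroid whose bounded complex is not shellable (Theorem~\ref{theo:nonshell}). So the first result does not extend to pseudo-hyperplanes.
\end{itemize}

In Section~\ref{sec:vectors} we use the descents to compute M\"obius numbers and $h$-vectors. Graphic arrangements are treated in Section~\ref{sec:graphs}, where the base points turn out to be shortest path distances.

\section{The positive chamber complex of an arrangement}
\label{sec:def}

Let $V=\RR^n$ with $n\geq2$, and let $\Ac$ be a finite set of linear hyperplanes of $V$ whose intersection is $\{0\}$. Its intersection lattice is denoted by $\LL$. The {\it faces} of $\Ac$ are taken to be closed cones. A {\it chamber} is a face of dimension $n$. Its faces of dimension $n-1$ are its {\it panels}, and the hyperplanes that they span are its {\it walls}.

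We fix a linear form $\rho$ on $V$ which is {\it generic}, meaning that it vanishes on no one-dimensional element of $\LL$.

\begin{defi}
A face $F$ is {\it positive} if $\rho\geq0$ on $F$. The positive faces form the {\it positive chamber complex} $\CCP$.
\end{defi}

Each face is generated by its rays, so genericity implies that $\rho>0$ on $F\setminus\{0\}$ when $F$ is positive. We identify $\CCP$ with the polytopal complex obtained by intersecting its nonzero faces with the affine hyperplane $\{\rho=1\}$.

An affine arrangement $\HH$ in $\RR^d$ is {\it without parallelism} if each of its hyperplanes meets each nonempty intersection of hyperplanes of $\HH$ that has positive dimension. This holds in general position, but it allows any number of hyperplanes through a point.

\begin{prop}\label{prop:affine}
Let $\HH$ be an affine arrangement in $\RR^d$ without parallelism, whose hyperplanes have no common point. Then its bounded complex is a positive chamber complex, with $n=d+1$.
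\end{prop}

\begin{proof}
Identify $\RR^d$ with the hyperplane $\{\rho=1\}$ of $\RR^{d+1}$, where $\rho$ is the last coordinate. Let $\Ac$ consist of the linear spans of the members of $\HH$. Take $k\leq d$ members of $\Ac$ with independent equations. The corresponding members of $\HH$ meet in an affine space of dimension $d-k$. Indeed, by induction the first $k-1$ of them meet in a space of dimension $d-k+1\geq1$. The last one meets this space by hypothesis, and does not contain it by independence.

It follows that the equations of $\Ac$ have rank $d+1$, since otherwise the members of $\HH$ would have a common point. The case $k=d$ shows that $\rho$ is generic. Finally, a face of $\HH$ is bounded precisely when $\rho$ is positive on all nonzero points of the corresponding face of $\Ac$.
\end{proof}

We refer to~\cite[Section~4.7]{om} and~\cite[Chapter~8]{ziegler} for shellability. Consider a pure polytopal complex, or more generally a pure regular cell complex. In dimension $0$, any ordering of the cells is a {\it shelling}. In positive dimension, a shelling is an ordering $R_1,R_2,\dots$ of the maximal cells such that $\partial R_1$ is shellable and, for $j>1$, the set $R_j\cap(R_1\cup\dots\cup R_{j-1})$ is the union of a nonempty initial segment of a shelling of $\partial R_j$. We need two classical results.

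\begin{prop}[Bruggesser and Mani~\cite{bm}]\label{prop:bm}
The boundary of a polytope $Q\subset\RR^d$ of dimension $d$ is shellable. If $p\notin Q$ lies on no facet hyperplane of $Q$, there is a shelling that begins with the facets whose hyperplanes separate $p$ from $Q$.
\end{prop}

\begin{prop}[Danaraj and Klee~\cite{dk}, see also {\cite[Section~4.7]{om}}]\label{prop:dk}
Suppose that in a shellable regular cell complex, each cell of codimension $1$ lies in at most two maximal cells, and at least one lies in only one. Then the complex is a piecewise linear (PL) ball.
\end{prop}

Given a base chamber, the {\it weak order}, or poset of regions~\cite{edelman}, compares two chambers by inclusion of the sets of hyperplanes that separate them from the base. Any linear extension of it is a shelling of the complex of all faces~\cite[Section~4.3]{om}. The proof in~\cite{djv} finds $\CCP$ as an initial segment of such a shelling. This is not possible in general.

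\begin{rema}\label{rema:six}
Let $L_1,L_2,L_3$ be lines in the plane that bound a triangle $T$. Choose $p_i\in L_i$ far from $T$. Let $L'_i$ be obtained by a very small rotation of $L_i$ around $p_i$, such that the part of the line near $T$ moves away from $T$. We can arrange that the six lines are in general position.

The thin triangle between $L_i$ and $L'_i$ with apex $p_i$ is a bounded chamber. Its neighbor across $L_i$ is unbounded, as it contains a half-line parallel to $L'_i$. If the bounded chambers formed an order ideal, the base chamber would lie on the same side of $L_i$ as this thin triangle, which is the side opposite to $T$. No point satisfies this for all three values of $i$.
\end{rema}

\section{A base point for each chamber}
\label{sec:base}

Choose a linear equation $\alpha_H$ for each $H\in\Ac$, and let $\Phi:=\{\pm\alpha_H : H\in\Ac\}$. We normalize the equations so that the following holds:
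\begin{equation}\label{eq:generic}
\text{if $\alpha(x)=1$ for $n$ independent forms $\alpha\in\Phi$, then $x$ lies on no hyperplane of $\Ac$.}
\end{equation}
This is achieved by replacing $\alpha_H$ with $\alpha_H/w_H$, for generic positive numbers $w_H$. Indeed, a failure of~\eqref{eq:generic} is one of finitely many nontrivial linear relations between the $w_H$.

For a subset $\Psi\subset\Phi$ that spans $V^*$, define the polyhedron
\[
P(\Psi):=\big\{x\in V \;:\; \alpha(x)\leq1 \text{ for all }\alpha\in\Psi\big\}.
\]

\begin{lemm}\label{lemm:lp}
The form $\rho$ is bounded above on $P(\Psi)$ if and only if it is nonnegative on the cone $\{x : \alpha(x)\geq0 \text{ for all }\alpha\in\Psi\}$. In this case:
\begin{enumerate}
\item[i)] the maximum is attained at a unique point $x$, which satisfies $\rho(x)>0$ and lies on no hyperplane of $\Ac$;
\item[ii)] if $\Psi'\subset\Psi$ contains every $\alpha\in\Psi$ with $\alpha(x)=1$, then $\Psi'$ spans $V^*$ and $x$ is the unique maximizer of $\rho$ on $P(\Psi')$.
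\end{enumerate}
\end{lemm}

\begin{proof}
The cone in the statement is the opposite of the recession cone of $P(\Psi)$, which gives the first assertion.

Since $\Psi$ spans $V^*$, the polyhedron contains no line. Each of its edges, bounded or not, is parallel to a one-dimensional element of $\LL$, so $\rho$ is constant on no edge. The face where $\rho$ is maximal is therefore a vertex $x$. We have $\rho(x)>0$ because $0$ is an interior point of $P(\Psi)$, and~\eqref{eq:generic} completes the proof of i).

The forms that take the value $1$ at a vertex span $V^*$. The polyhedra $P(\Psi)$ and $P(\Psi')$ coincide near $x$. So $x$ is a strict local maximum of $\rho$ on the convex set $P(\Psi')$, which proves ii).
\end{proof}

For a face $F$, let
\[
\Phi_F:=\{\alpha\in\Phi : \alpha\geq0 \text{ on } F\},\qquad P_F:=P(\Phi_F).
\]
The set $\Phi_F$ contains both $\alpha_H$ and $-\alpha_H$ if $F\subset H$, and exactly one of them otherwise. The cone defined by $\Phi_F$ is $F$. By Lemma~\ref{lemm:lp}, {\it the face $F$ is positive if and only if $\rho$ is bounded above on $P_F$.}

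\begin{defi}
The {\it base point} $x_F$ of a positive face $F$ is the point where $\rho$ attains its maximum on $P_F$. Let $R$ be a positive chamber. Its {\it length} $\ell(R)$ is the number of hyperplanes of $\Ac$ that separate $R$ from $x_R$. A wall of $R$ is a {\it descent} if it separates $R$ from $x_R$, and an {\it ascent} otherwise.

For positive chambers, we write $R'\prec R$ if either $\rho(x_{R'})<\rho(x_R)$, or $\rho(x_{R'})=\rho(x_R)$ and $\ell(R')<\ell(R)$.
\end{defi}

Among the chambers with a given base point $x$, the order $\prec$ refines the weak order based at the chamber containing $x$. The next lemma plays the role of the order ideal property in~\cite{djv}.

\begin{lemm}\label{lemm:descent}
Let $H$ be a descent of a positive chamber $R$, and let $R'$ be the chamber adjacent to $R$ across $H$. Then $R'$ is positive and $R'\prec R$.
\end{lemm}

\begin{proof}
Let $\alpha\in\Phi_R$ be the form with kernel $H$, and put $\Psi:=\Phi_R\setminus\{\alpha\}$. Then $\Phi_{R'}=\Psi\cup\{-\alpha\}$, so $P_{R'}\subset P(\Psi)$. Since $H$ is a descent, $\alpha(x_R)<0$. By Lemma~\ref{lemm:lp}, the point $x_R$ is the unique maximizer of $\rho$ on $P(\Psi)$.

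So $\rho$ is bounded above on $P_{R'}$, and $R'$ is positive. Moreover, either $\rho(x_{R'})<\rho(x_R)$ or $x_{R'}=x_R$. In the second case, $\ell(R')=\ell(R)-1$.
\end{proof}

\begin{lemm}\label{lemm:ascent}
Let $F$ be a face of a positive chamber $R$, and suppose that no descent of $R$ contains $F$. Then $R\prec R'$ for every other positive chamber $R'$ containing $F$.
\end{lemm}

\begin{proof}
Put $x:=x_R$. The cone $R+\Span(F)$ is a chamber of the arrangement $\{H\in\Ac : F\subset H\}$, and it is cut out by the walls of $R$ that contain $F$. These walls are ascents, so $x$ belongs to this cone. As $x$ lies on no hyperplane, we get
\begin{equation}\label{eq:local}
\alpha(x)>0\quad\text{for every $\alpha\in\Phi_R$ that vanishes on $F$.}
\end{equation}

Let $\beta\in\Phi_{R'}$. If $\beta\in\Phi_R$, then $\beta(x)\leq1$. Otherwise $-\beta\in\Phi_R$, so $\beta$ vanishes on $R\cap R'\supset F$, and $\beta(x)<0$ by~\eqref{eq:local}. This shows that $x\in P_{R'}$. Therefore either $\rho(x_{R'})>\rho(x)$ or $x_{R'}=x$.

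In the second case, \eqref{eq:local} shows that $x$ is on the same side as $R$ of each hyperplane separating $R$ from $R'$. So $\ell(R')>\ell(R)$.
\end{proof}

\begin{lemm}\label{lemm:pure}
Every positive face, including $\{0\}$, is contained in a positive chamber.
\end{lemm}

\begin{proof}
Let $F$ be positive. Let $R$ be the chamber containing $y+\varepsilon x_F$, where $y$ is in the relative interior of $F$ and $\varepsilon>0$ is small. Then $F\subset R$, and $\Phi_R$ is obtained from $\Phi_F$ by removing forms that are negative at $x_F$. By Lemma~\ref{lemm:lp}, the point $x_F$ maximizes $\rho$ on $P_R$. So $R$ is positive.
\end{proof}

\section{Topology of the bounded complex}

By Lemma~\ref{lemm:pure}, the complex $\CCP$ is nonempty, and pure of dimension $n-1$.

\begin{theo}\label{theo:shell}
Any linear extension $R_1,R_2,\dots$ of $\prec$ is a shelling of $\CCP$. In particular, the bounded complex of an arrangement as in Proposition~\ref{prop:affine} is shellable.
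\end{theo}

\begin{proof}
Let $j>1$. We first check that $R_j$ has a descent. If it had none, Lemma~\ref{lemm:ascent} with $F=\{0\}$ would give $R_j\prec R_1$.

Let $D_j$ be the union of the panels of $R_j$ that span a descent. We claim that
\[
R_j\cap(R_1\cup\dots\cup R_{j-1})=D_j.
\]
By Lemma~\ref{lemm:descent}, each of these panels lies in an earlier chamber. Conversely, let $i<j$. The common face $R_i\cap R_j$ is contained in a descent of $R_j$, since otherwise Lemma~\ref{lemm:ascent} would give $R_j\prec R_i$. So it is contained in $D_j$, and the claim follows.

Now pass to the affine hyperplane $\{\rho=1\}$, where $R_j$ becomes a polytope $Q$. Since $\rho(x_{R_j})>0$, the point $p:=x_{R_j}/\rho(x_{R_j})$ is on the same side as $x_{R_j}$ of every hyperplane of $\Ac$. So $p$ is outside $Q$ and on no facet hyperplane, and $D_j$ becomes the union of the facets whose hyperplanes separate $p$ from $Q$. By Proposition~\ref{prop:bm}, these facets form an initial segment of a shelling of $\partial Q$. The same proposition shows that the boundary of the first polytope is shellable.
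\end{proof}

\begin{theo}[Zaslavsky's conjecture]\label{theo:ball}
Let $\HH$ be an affine arrangement in $\RR^d$ without parallelism, whose hyperplanes have no common point. Then its bounded complex is a PL ball of dimension $d$.
\end{theo}

\begin{proof}
The bounded complex is a shellable complex of dimension $d$ by Theorem~\ref{theo:shell}. As it is a compact subset of $\RR^d$, each face of dimension $d-1$ lies in at most two chambers, and some face lies in only one. Apply Proposition~\ref{prop:dk}.
\end{proof}

If the hyperplanes do have a common point, the bounded complex is reduced to this point or is empty, so nothing is lost by excluding this case.

\section{\texorpdfstring{Descents and the $h$-vector}{Descents and the h-vector}}
\label{sec:vectors}

Let $\mu(X)$ denote the M\"obius number of the interval between $X$ and $\{0\}$ in $\LL$. A theorem of Greene and Zaslavsky~\cite{gz} states that the number of positive chambers is $|\mu(V)|$. As in~\cite[Section~6]{djv}, we can apply it to the arrangement induced on $X\in\LL$. It follows that $|\mu(X)|$ is the number of positive faces that span $X$.

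\begin{prop}\label{prop:mobius}
For $X\in\LL$, the number $|\mu(X)|$ counts the positive chambers $R$ such that $R\cap X$ spans $X$ and no descent of $R$ contains $X$.
\end{prop}

\begin{proof}
Associate to each positive face $F$ spanning $X$ the first chamber of the shelling that contains it. By Lemmas~\ref{lemm:descent} and~\ref{lemm:ascent}, a positive chamber $R\supset F$ is the first one if and only if none of its descents contains $F$. The face is recovered as $R\cap X$, so we have a bijection.
\end{proof}

Let $\asc(R)$ and $\des(R)$ be the numbers of ascents and descents of $R$.

\begin{prop}
If all chambers of $\Ac$ are simplicial cones, then
\begin{equation}\label{eq:euler}
\sum_{X\in\LL}|\mu(X)|\,(z-1)^{\codim X}=\sum_{R}z^{\asc(R)},
\end{equation}
where $R$ runs over the positive chambers. The $h$-polynomial of $\CCP$ is $\sum_R z^{\des(R)}$.
\end{prop}

\begin{proof}
The faces of a simplicial chamber $R$ correspond to the subsets of its walls. Those that lie in no descent correspond to the sets of ascents. By Proposition~\ref{prop:mobius}, the chamber $R$ thus contributes $\sum_k\binom{\asc(R)}{k}(z-1)^k=z^{\asc(R)}$ to the left-hand side of~\eqref{eq:euler}. The second assertion is the usual formula for the $h$-polynomial of a shelled simplicial complex.
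\end{proof}

The left-hand side of~\eqref{eq:euler} is the {\it primitive Eulerian polynomial} of~\cite{bhs}. So this polynomial is given by a descent statistic for every simplicial arrangement and every generic $\rho$, with no condition on the angles.

\section{The case of graphs}
\label{sec:graphs}

Let $\Gamma$ be a connected simple graph on $\{0,1,\dots,n\}$, with generic positive edge lengths $w_{uv}$. We write points of $V$ as $(x_1,\dots,x_n)$ and put $x_0=0$. The {\it graphic arrangement} has one hyperplane $x_u=x_v$ for each edge, and we take the equations $\pm(x_v-x_u)/w_{uv}$. Its chambers correspond to the acyclic orientations of $\Gamma$, where $u\to v$ means that $x_u\leq x_v$ on the chamber.

Let $\rho:=x_1+\dots+x_n$. Each one-dimensional element of $\LL$ is spanned by a vector with entries in $\{0,1\}$, so $\rho$ is generic.

\begin{prop}
A chamber $R$ is positive if and only if $0$ is the only source of the corresponding orientation. In this case, the $v$th coordinate of $x_R$ is the length of a shortest directed path from $0$ to $v$.
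\end{prop}

\begin{proof}
The polyhedron $P_R$ is defined by $x_v\leq x_u+w_{uv}$ for the arcs $u\to v$. If $0$ is the only source, every vertex can be reached from $0$. The vector of distances then belongs to $P_R$, and it dominates every point of $P_R$ in each coordinate. Otherwise, the indicator vector of the set of unreachable vertices is a nonzero recession direction of $P_R$, along which $\rho$ increases.
\end{proof}

The first assertion is due to Greene and Zaslavsky~\cite{gz}. Theorem~\ref{theo:shell} now says that we get a shelling by sorting the orientations according to the sum of the distances from $0$. Ties are broken by the number of arcs along which the distance decreases.

For example, let $\Gamma$ be a $4$-cycle with $w_{01}=1$, $w_{12}=2$, $w_{23}=4$, $w_{03}=8$. There are three positive chambers, where the sink is respectively $3$, $2$, $1$. Their base points are
\[
(1,3,7),\qquad(1,3,8),\qquad(1,12,8).
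\]
They are, in this order, a triangle, a quadrilateral, and a triangle: the three bounded regions of four generic lines.

When $\Gamma$ is complete and the edges at $0$ are shorter than all others, every base point is $(w_{01},\dots,w_{0n})$. We then recover a weak order shelling, as in the example for the symmetric group in~\cite[Section~7]{djv}.

\section{Topology in the case of oriented matroids}
\label{sec:om}

We follow~\cite{om} for oriented matroids, which are assumed to have no loops, and~\cite{rs} for PL topology. The order complex of a poset $K$ is denoted by $\Delta(K)$. Recall from~\cite[Section~4.3]{om} that the nonzero covectors of an oriented matroid of rank $r$ form the face poset of a regular cell decomposition of a PL sphere of dimension $r-1$. Any linear extension of the weak order on topes is a shelling of it.

Let $\MM$ be an oriented matroid of rank $n\geq2$ on $E\cup\{g\}$. Its {\it bounded complex} $\BB(\MM,g)$ consists of the nonzero covectors $X$ such that $Y_g=+$ for all covectors $Y$ with $0<Y\leq X$. We say that $g$ is {\it generic} if $E$ has rank $n$ and $g$ lies in no hyperplane spanned by elements of $E$. In the realizable case, this is the setting of Section~\ref{sec:def} with $g=\rho$.

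Linear programming is no longer available here. We use instead the weak order on the chambers that meet the {\it negative} side of $g$. The strategy of combining an analysis of links with regular neighborhoods is that of Dong~\cite{dong}. The first lemma is a variant of known facts on endo-collapsible manifolds~\cite{benedetti}.

\begin{lemm}\label{lemm:interior}
Let $B$ be a shellable regular cell complex which is a PL ball, and let $I(B)$ be the poset of its cells that are not contained in $\partial B$. Then $\Delta(I(B))$ is collapsible.
\end{lemm}

\begin{proof}
We use induction on the dimension, then on the number of maximal cells. If there is only one maximal cell, $I(B)$ has one element. Otherwise, let $T$ be the last cell of a shelling, let $B'$ be the union of the previous ones, and put $D:=T\cap B'$. Both $B'$ and $D$ are shellable PL balls, and
\[
I(B)=I(B')\sqcup I(D)\sqcup\{T\}.
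\]
If a vertex of a simplicial complex has a collapsible link, the complex collapses onto the deletion of this vertex. We use this to delete first $T$, then the elements of $I(D)$ by increasing dimension.

The link of $T$ is $\Delta(I(D))$, which is collapsible by induction. When we come to $X\in I(D)$, all smaller elements have been deleted. The remaining larger elements are the cells of $B'$ that strictly contain $X$. Their order complex is the link of a boundary simplex in the barycentric subdivision of $B'$, and this subdivision is shellable~\cite[Section~4.7]{om}. So it is a shellable simplicial ball, hence collapsible. We end with $\Delta(I(B'))$, which is collapsible by induction.
\end{proof}

The next statement is more general than what we need, so that it passes to links.

\begin{prop}\label{prop:avoid}
Let $\NN$ be an oriented matroid on $E\sqcup G$, where $G\neq\varnothing$ and $E$ has rank $r\geq1$. Let $\sigma\in\{+,-\}^G$ and
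\[
\UU:=\big\{Y|_E \;:\; Y\text{ is a covector of $\NN$ with } Y|_G=\sigma\big\}.
\]
Assume that $0\notin\UU$, and let $K$ be the poset of nonzero covectors of $\NN|E$ that are not in $\UU$. Then $\Delta(K)$ is a PL sphere of dimension $r-1$ if $\UU=\varnothing$, and a PL ball of dimension $r-1$ otherwise.
\end{prop}

\begin{proof}
Let $S$ be the order complex of the nonzero covectors of $\NN|E$. If $\UU=\varnothing$, then $\Delta(K)=S$. Assume now that $\UU\neq\varnothing$. Composition of covectors shows that $\UU$ is an order filter, so $K$ is an order ideal.

The topes of $\NN$ that restrict to $\sigma$ form an order ideal in the weak order based at one of them. They generate a shellable complex $B$, which is a PL ball by Proposition~\ref{prop:dk}. A cell is in $I(B)$ if and only if all topes above it are in $B$, that is, if and only if it restricts to $\sigma$. So restriction to $E$ is an isomorphism from $I(B)$ to $\UU$. By Lemma~\ref{lemm:interior}, $\Delta(\UU)$ is collapsible. In particular $\Delta(\UU)\neq S$, so $K\neq\varnothing$. This settles the case $r=1$, and we continue by induction on $r$.

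Let us check that $\Delta(K)$ is a PL manifold of dimension $r-1$. The link of $X\in K$ is the join of $\Delta(K_{<X})$ and $\Delta(K_{>X})$. Let $E'\subset E$ be the zero set of $X$, and $r'<r$ its rank. The first factor is the boundary of the cell $X$, a PL sphere of dimension $r-r'-2$. If $r'=0$, there is no second factor. Otherwise, restriction identifies the covectors of $\NN|E$ above $X$ with the covectors of $\NN|E'$. Under this identification, $K_{>X}$ is the poset of the statement for the data
\[
E',\qquad G':=G\cup(E\setminus E'),\qquad \sigma':=(\sigma,X|_{E\setminus E'}).
\]
The hypothesis on the zero covector holds because $X\notin\UU$. By induction, the second factor is a PL ball or sphere of dimension $r'-1$. So the link is a PL ball or sphere of dimension $r-2$.

Now $\Delta(\UU)$ and $\Delta(K)$ are the subcomplexes of $S$ induced by complementary sets of vertices. Their derived neighborhoods cover $S$ and meet along their common boundary. We use three facts from~\cite[Chapter~3]{rs}.
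\begin{itemize}
\item A regular neighborhood of a collapsible polyhedron is a PL ball (Whitehead). This applies to the neighborhood of $\Delta(\UU)$.
\item The closure of the complement of a full-dimensional PL ball in a PL sphere is a PL ball (Newman). So the neighborhood of $\Delta(K)$ is a PL ball.
\item A regular neighborhood of a compact PL submanifold of codimension $0$ is obtained by adding a collar, so it is PL homeomorphic to this submanifold.
\end{itemize}
It follows that $\Delta(K)$ is a PL ball.
\end{proof}

\begin{theo}\label{theo:omball}
If $g$ is generic in $\MM$, then $\BB(\MM,g)$ is a PL ball of dimension $n-1$.
\end{theo}

\begin{proof}
Apply Proposition~\ref{prop:avoid} with $\NN=\MM$, $G=\{g\}$, and $\sigma=-$. We have $\UU\neq\varnothing$ because $g$ is not a loop, and $0\notin\UU$ because $E$ has full rank. It remains to see that restriction to $E$ is an isomorphism from $\BB(\MM,g)$ to $K$.

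Let $X\in\BB(\MM,g)$, so that $X=(X|_E,+)$ with $X|_E\neq0$. If $(X|_E,-)$ were a covector, elimination would give the nonzero covector $(X|_E,0)\leq X$, which is excluded. So $X|_E\in K$.

Conversely, let $Y$ be a covector of $\MM$ with $Y|_E\in K$. We claim that $Y_g=+$. It is clear that $Y_g\neq-$. Choose a covector $Z$ of $\MM$ such that $Z|_E$ is a cocircuit of $\MM|E$ below $Y|_E$. We have $Z_g\neq0$ by genericity, and $Z_g\neq-$ since $K$ is an order ideal. If $Y_g=0$, then $Y\circ(-Z)=(Y|_E,-)$, a contradiction. This proves the claim. So each element of $K$ has a unique lift to $\MM$. The claim also applies to all nonzero covectors below this lift, which is therefore in $\BB(\MM,g)$.
\end{proof}

\section{A non-shellable bounded complex}

In a uniform oriented matroid of rank $r$, every tope has at least $r$ walls, and it is {\it simplicial} if it has exactly $r$. Our starting point is the following example.

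\begin{prop}[Richter-Gebert~\cite{rg}]\label{prop:rg}
There is a uniform oriented matroid $\Rc$ of rank $4$ on $20$ elements, with an element $f$ that is not a wall of any simplicial tope.
\end{prop}

Let $E$ be the set of the $19$ other elements, and let
\[
\TT:=\big\{\tau\in\{+,-\}^E \;:\; (\tau,+)\text{ is a tope of }\Rc\big\}.
\]
The nonzero sign vectors on $E$ are the faces of the boundary of a cross-polytope. Let $\Sigma$ be the simplicial subcomplex whose facets are the elements of $\TT$. The link between such complexes and simplicial topes goes back to Hall~\cite{hall}, see also~\cite{ccmw}. We include a proof of the fact that we need.

\begin{lemm}\label{lemm:hall}
The complex $\Sigma$ is not shellable.
\end{lemm}

\begin{proof}
Suppose that $\tau$ is the last facet of a shelling. Let $J$ be the set of $e\in E$ such that changing the sign of $\tau_e$ gives an element of $\TT$. These are the walls of the tope $(\tau,+)$ other than $f$, so $|J|\geq3$.

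The link of $\tau|_{E\setminus J}$ in $\Sigma$ inherits a shelling. Its last facet is $\tau|_J$, whose whole boundary lies in earlier facets. So this link has nonzero homology in degree $|J|-1$. As it is a subcomplex of the boundary of the cross-polytope on $J$, it is this entire sphere. Thus every element of $\{+,-\}^J$ is the restriction of an element of $\TT$.

Any four elements of $E$, together with $f$, support a circuit that is positive at $f$. No tope agrees with this circuit on its support. It follows that $|J|=3$. So the walls of $(\tau,+)$ are $f$ and the three elements of $J$, which contradicts Proposition~\ref{prop:rg}.
\end{proof}

\begin{theo}\label{theo:nonshell}
There is a uniform oriented matroid $\MM$ of rank $20$ on $24$ elements, with an element $g$ such that $\BB(\MM,g)$ is not shellable.
\end{theo}

\begin{proof}
The idea is to make $\Sigma$ appear as the link of a vertex, using duality.

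We use lexicographic extensions~\cite[Section~7.2]{om}. Given a basis $b_1,\dots,b_4$ and signs $s_1,\dots,s_4$, the extension $[b_1^{s_1},\dots,b_4^{s_4}]$ adds an element whose sign on an old cocircuit $Y$ is $s_iY_{b_i}$, for the first $i$ with $Y_{b_i}\neq0$. It preserves uniformity.

Fix distinct $e_1,e_2,e_3\in E$. Put $f_1:=f$, and let $\Rc'$ be obtained from $\Rc$ by adding $f_2,f_3,f_4$ one after the other, each time by the rule $[f^+,e_1^+,e_2^+,e_3^+]$. Let $F:=\{f_1,\dots,f_4\}$. We claim that
\begin{equation}\label{eq:topes}
\tau\in\TT\quad\Longleftrightarrow\quad(\tau,+_F)\text{ is a tope of }\Rc'.
\end{equation}
The implication from right to left is clear. If $\tau\in\TT$, there is a cocircuit $Y\leq(\tau,+)$ of $\Rc$ with $Y_f=+$. It extends to a cocircuit of $\Rc'$ that is positive on $F$. Composing this cocircuit with any tope of $\Rc'$ that extends $(\tau,+)$ gives $(\tau,+_F)$.

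Let $\Rc''$ be the extension of $\Rc'$ by an element $g=[f_1^-,f_2^-,f_3^-,f_4^-]$. The circuit supported on $F\cup\{g\}$ has constant sign, by orthogonality with the cocircuits that vanish on three elements of $F$. Let $\MM$ be the dual of $\Rc''$. It is uniform of rank $20$ on $24$ elements, and $v:=(0_E,+_F,+_g)$ is one of its cocircuits. So $v$ is a vertex of $\BB(\MM,g)$.

Since $E$ is independent in $\MM$, the covectors above $v$ are all the sign vectors $(X,+_F,+_g)$ with $X\in\{+,-,0\}^E$. The covectors of $\MM$ that vanish at $g$ are the vectors of $\Rc'$. So $(X,+_F,+_g)$ is bounded if and only if no nonzero vector of $\Rc'$ is below $(X,+_F)$. By the Farkas lemma for oriented matroids~\cite[Section~3.4]{om}, this holds if and only if $(X,+_F)$ is below a tope of $\Rc'$. By~\eqref{eq:topes}, the cells of $\BB(\MM,g)$ strictly above $v$ therefore form the face poset of $\Sigma$.

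Suppose that $\BB(\MM,g)$ has a shelling. Let $T'$ precede $T$, where both are maximal cells containing $v$. Their intersection is contained in a facet of $T$ that lies in an earlier maximal cell, and this cell again contains $v$. So the induced order on the maximal cells containing $v$ is a shelling of $\Sigma$. This contradicts Lemma~\ref{lemm:hall}.
\end{proof}

In a uniform oriented matroid with more elements than its rank, every element is generic. So the complex in Theorem~\ref{theo:nonshell} is a non-shellable PL ball, by Theorem~\ref{theo:omball}.

\section{Final remarks}

Several questions are suggested by these results.

The non-shellable ball above has dimension $19$. The construction applies to any uniform oriented matroid of rank $4$ with the property in Proposition~\ref{prop:rg}, so the smaller examples in~\cite{br,hall} lower this number. We do not know the smallest dimension in which shellability fails. We also do not know if it holds for all Euclidean oriented matroids, where linear programs cannot cycle.

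We have not treated arrangements with parallelism. Their bounded complex is sometimes a ball, as for a rectangular grid, and sometimes not. It would be useful to characterize the first case, and to decide if such a ball is always shellable.

Finally, the points $x_R$ depend on the normalization of the equations. For a reflection arrangement, the argument of~\cite{djv} uses a single base point. One may ask how few base points suffice for a given arrangement. Remark~\ref{rema:six} shows that a single weak order is not always enough.

\end{document}
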